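\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Ex}{\mathbb E}
\newcommand{\cS}{\mathcal S}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cY}{\mathcal Y}
\newcommand{\done}{\hfill$\square$\par\bigskip}
\begin{document}

\begin{center}
\bf On constant periodizations over arbitrary sets of translations
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We prove that the periodizations of a set of finite positive measure in $\R^d$, $d\ge2$, over the rotated copies of an arbitrary set of translations are never constant. Hence no set of positive upper density has a measurable Steinhaus set. This includes every lattice in the plane, rational or not. The proof uses no number theory and rests on an $L^2$ estimate for crossing spheres.
\end{abstract}

\noindent{\bf 0. Introduction.}

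Fix $d\ge2$ and a nonempty countable set $\Lambda\subset\R^d$. To $f\in L^1(\R^d)$ we attach the periodizations
$$g_\rho(x)=\sum_{\nu\in\Lambda}f(\rho(x-\nu)),\qquad \rho\in SO(d).$$
If $f=\chi_E$, then $g_\rho(x)$ counts the points of $E$ on a congruent copy of $\Lambda$. The measurable Steinhaus problem asks whether this count can equal $1$ for almost all $x$ and $\rho$. Such an $E$ is called a measurable Steinhaus set for $\Lambda$. We solve the problem for all $E$ of finite measure, with no assumption on $\Lambda$.

Steinhaus's own question concerns $\Lambda=\Z^2$. Jackson and Mauldin \cite{JM} constructed a solution without requiring measurability. Croft \cite{Cr} and Beck \cite{B} showed that a measurable solution is unbounded. Kolountzakis and Wolff \cite{KW}, improving on \cite{K}, showed that it has $\int_E|x|^s dx=\infty$ for $s>46/27$. Its existence is listed as open in \cite{L}. For $\Z^d$ with $d\ge3$ there is no measurable solution \cite{KW,KP1}; see \cite{CM} for other lattices with rational quadratic forms. When $d\ge4$ this also follows by applying to $\chi_E-\chi_{E+h}$ the inequality of Kovrijkine \cite{Ko}, which bounds $\|f\|_2$ by $\|f\|_1$ and the $L^2$-norm of the periodizations. These proofs of non-existence depend on the arithmetic of sums of squares. Beyond lattices, Kolountzakis and Papadimitrakis \cite{KP2} treated finite sets $\Lambda$ and $\Lambda=\Z\times\{0\}$.

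Our main result is

\medskip
{\bf Theorem 1}: {\it let $d\ge2$, let $\Lambda\subset\R^d$ be nonempty and countable, and let $f=\chi_E$, where $E$ is measurable and $0<|E|<\infty$. Then there is no finite $k$ such that $g_\rho(x)=k$ for almost all $(x,\rho)\in\R^d\times SO(d)$.}

\medskip
{\bf Corollary}: {\it if $\limsup_{R\to\infty}\sup_z R^{-d}\#\{\nu\in\Lambda:|\nu-z|<R\}>0$, then $\Lambda$ has no measurable Steinhaus set. In particular, no lattice and no Delone set in $\R^d$, $d\ge2$, has one.}

\medskip
We will work with an equivalent probabilistic statement. By an {\it invariant process} we mean a random locally finite set $X\subset\R^d$, not almost surely empty, whose law is invariant under translations and under $SO(d)$. Multiple points are allowed and are counted with multiplicity. We write $X(F)=\sum_{x\in X}F(x)$ and $X(E)=X(\chi_E)$.

\medskip
{\bf Theorem 1}$'$: {\it let $d\ge2$, let $X$ be an invariant process, and let $0<|E|<\infty$. Then $X(E)$ is not almost surely equal to a finite constant.}

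\medskip
The main step is an $L^2$ estimate. Let $K$ be the expected counting measure of the nonzero vectors leading from a typical point of $X$ to the other points (see Section 1). For a randomly placed lattice $\Lambda$ we have $K*F(x)=\int\sum_{\nu\ne0}F(x+\rho\nu)\,d\rho$. Let $B_R$ be the ball of radius $R$ about the origin.

\medskip
{\bf Theorem 2}: {\it let $d\ge2$ and let $X$ be an invariant process with at most $C_0$ points in every unit ball. For all $k,R,\epsilon>0$ there is an $M$ with the following property. If $T\subset\R^d\setminus B_M$ is a Borel set, $|T|\le1/M$, and $X(T)\le k$ almost surely, then}
$$\int_{B_R}(K*\chi_T)^2\,dx\le\epsilon|T|.$$

The bound $C|T|$ is trivial here, and the small factor is used as follows. If $X(E)$ is constant, the distant points of $E$ force holes in the central part of $E$, and these holes must in turn be compensated by distant points. By Theorem 2 the two requirements are compatible only if the tail of $E$ decays faster than any power of the logarithm. This gives enough regularity to absorb the logarithmic loss in a Kakeya-type inequality. A rotation about a distant point then produces a contradiction.

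\bigskip
\noindent{\bf 1. Random sets of translations.}

The letters $C,c$ denote positive constants which may change from line to line, and $A\lesssim B$ means $A\le CB$. Dependence on the parameter $L$, which appears later, is always displayed. We take $E$ to be Borel and put $f=\chi_E$.

We first reduce {\bf Theorem 1} to {\bf Theorem 1}$'$. The constant $k$ would have to be a positive integer. Let $\cY$ be the collection of countable multisets $Y$ such that $(\theta Y)(E)=k$ for almost every rigid motion $\theta$. Integration over translations gives
\begin{equation}\label{dens}
Y(z+B_R)\,|E\cap B_R|\le k|B_{2R}|.
\end{equation}
Thus the members of $\cY$ have a bounded number of points in every unit ball. For $\varphi\in C_c^\infty$ the suprema of $|f*\varphi|$ over the unit lattice cubes are summable. Hence $(\theta Y)(f*\varphi)$ is continuous in $\theta$, and in $Y$ for the vague topology, among multisets obeying this bound. Such a multiset belongs to $\cY$ exactly when
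\begin{equation}\label{smooth}
(\theta Y)(f*\varphi)=k\int\varphi\qquad\text{for all $\theta$ and all $\varphi\in C_c^\infty$.}
\end{equation}
So $\cY$ is compact and invariant under rigid motions.

If Theorem 1 fails, then $-\Lambda\in\cY$. Average over translations in large balls, take a weak limit, and average over $SO(d)$. This gives an invariant process with values in $\cY$, and $X(E)=k$ almost surely by Fubini's theorem. Conversely, an invariant process with $X(E)=k$ lies in $\cY$ almost surely. The {\bf Corollary} follows from Theorem 1, since (\ref{dens}) does not require $|E|<\infty$ and, under the density hypothesis, implies it.

From now on $X$ is an invariant process with at most $C_0$ points in every unit ball. Let $\lambda>0$ be its intensity. Let $X_0$ be its Palm version, defined by $\lambda|B_1|\,\Ex F(X_0)=\Ex\sum_{x\in X\cap B_1}F(X-x)$, and put $X_x=x+X_0$. The Campbell formula (\cite{DV}, Chapter 13) states that for $F\ge0$
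\begin{equation}\label{camp}
\Ex\sum_{x\in X}F(x,X)=\lambda\int\Ex F(x,X_x)\,dx .
\end{equation}
The law of $X_0$ is invariant under rotations. Therefore, if $d_y\theta$ is the Haar probability measure on the rotations about $y$,
\begin{equation}\label{rot}
\Ex\sum_{y\in X}F(y,X)=\Ex\sum_{y\in X}\int F(y,\theta X)\,d_y\theta .
\end{equation}
Write the expected counting measure of $X_0$ as $\gamma=\alpha\delta_0+K$, where $K(\{0\})=0$ and $\alpha\ge1$. It is radial, it gives mass at most $C_0$ to every unit ball, and
\begin{equation}\label{pair}
\Ex\sum_{x,x'\in X}F(x,x')=\lambda\iint F(x,x+v)\,d\gamma(v)\,dx .
\end{equation}
In particular $\gamma$ is positive definite. Also, $X(T)\le k$ almost surely implies $\gamma*\chi_T\le k$ almost everywhere, with equality if $X(T)=k$.

\medskip
{\bf Lemma 1} {\it Let $\Sigma$ be a piece of a sphere or a hyperplane, of diameter at most $R$, with surface measure $\sigma$. For $x\in\Sigma$ let $A_x$ be the set of vectors of length at least $\beta$ which make an angle at least $\beta$ with the normal line at $x$. Then for Borel $F\ge0$
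$$\int_\Sigma\int_{A_x}F(x+v)\,dK(v)\,d\sigma(x)\le C\|F\|_1,$$
where $C$ depends only on $d,C_0,R,\beta$.}

\medskip
Proof of {\bf Lemma 1}:

Fix $x_0\in\Sigma$ and $r\ge\beta$. On the set where $x\in\Sigma$, $v\in A_x$ and $|v|=r$, the map $(x,v)\mapsto x+v$ has Jacobian bounded below. The fibre over $y$ corresponds to a piece of a $(d-2)$-sphere of diameter at most $R$, so its measure is bounded. It is empty unless $|r-|y-x_0||\le R$. By the coarea formula the left side is at most
$$C\int F(y)\int_{|v|\ge\beta,\ ||v|-|y-x_0||\le R}|v|^{1-d}\,dK(v)\,dy,$$
and the inner integral is bounded.\done

\noindent{\bf 2. Crossings of spheres.}

Write $x=(t,z)\in\R^{d-1}\times\R$. A distant point $y$ in the direction $e=(b,-\sqrt{1-|b|^2})$ will be described by $u=u(y)=(b,\kappa)$, where $\kappa=1/|y|$. Put
$$\ell_u(x)=|x-y|-|y|=\frac{\kappa|x|^2-2e\cdot x}{1+|e-\kappa x|}.$$
This is smooth up to $\kappa=0$, and $\ell_u(x)=z-b\cdot t+\frac\kappa2|t|^2+O(|u|^2)$ for bounded $x$. Let $\epsilon_0$ be small, depending only on $d$, and let
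$$\cS=\{(u,a):\ |u|\le\epsilon_0,\ \kappa>0,\ |a|\le2\}\subset\R^{d+1}.$$
Near the origin the sphere $\{\ell_u=a\}$ is the graph of a function $\phi=\phi_{u,a}$, which we identify with $(u,a)$. The difference $\phi_{u,a}-(a+b\cdot t-\frac\kappa2|t|^2)$ is smooth in all variables and vanishes to second order at $u=0$. Hence, in $C^2(|t|\le2)$,
\begin{equation}\label{graph}
\phi_{u,a}-\phi_{u',a'}=a-a'+(b-b')\cdot t-\tfrac12(\kappa-\kappa')|t|^2+O\big(\epsilon_0(|u-u'|+|a-a'|)\big).
\end{equation}

Let $L\ge20$ and $\kappa,\kappa'\le1/(10L)$. By smoothness,
\begin{equation}\label{lip}
|\ell_u(x)-\ell_{u'}(x)|\le C_L|u-u'|\qquad\text{for }|x|\le2L.
\end{equation}
Moreover, if $|x|\le3$ and $F\ge0$ is supported in $[-2,2]$, then
\begin{equation}\label{spread}
\int_{20\le|v|\le L}F(\ell_u(x+v))\,dK(v)\le C_L\int F .
\end{equation}
Indeed, fix $s=|v|$ and put $r=|x-y|\ge9L$ and $r'=|x+v-y|$. The cosine of the angle between $v$ and $x-y$ is $(r'^2-r^2-s^2)/(2rs)$. In the relevant range $|r'-r|\le5$. There the cosine is a $1$-Lipschitz function of $r'$ and lies in $[-\frac12,\frac12]$, where its distribution has a bounded density. This proves (\ref{spread}). It follows that for $|a|\le1$ and all $r>0$
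\begin{equation}\label{spread2}
K\{v:\ 20\le|v|\le L,\ |\ell_u(x+v)-a|\le r\}\le C_Lr .
\end{equation}

We next set up the $L^2$ method of C\'ordoba \cite{Co}. Call a finite measure $\mu$ on $\cS$ {\it admissible} if it is absolutely continuous with respect to the product of Lebesgue measure in the centre of the sphere and some $\sigma$-finite measure in its radius. Writing $\phi=\phi^0+h$ with $\phi^0(0)=0$, we then have $d\mu=w(\phi^0,h)\,d\mu^0\,dh$, where $\mu^0$ has no atoms. For $x=(t,z)$ with $|t|\le1$, let $\mu_x$ be the measure $w(\phi^0,z-\phi^0(t))\,d\mu^0$ on the graphs through $x$, and let $m(x)$ be its mass. Thus $d\mu(\phi)\,dt=d\mu_x(\phi)\,dx$.

A {\it crossing} is a triple $(\phi,\psi,t)$ with $|t|\le1$ and $\phi(t)=\psi(t)$. The measure $d\pi=d\mu_x(\phi)\,d\mu_x(\psi)\,dx$ on crossings is symmetric in $\phi,\psi$ and has mass $\int m^2$. We have $d\pi=d\pi_\phi\,d\mu(\phi)$, where
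\begin{equation}\label{coarea}
d\pi_\phi(\psi,t)=d\mu_{(t,\phi(t))}(\psi)\,dt
=\frac{d\mathcal H^{d-2}|_{\{\phi=\psi\}}(t)}{|\nabla(\phi-\psi)(t)|}\,d\mu(\psi).
\end{equation}
The second equality holds for almost every $\phi$. It is the coarea formula for the analytic function $\phi^0-\psi^0$, which is nonconstant for almost every pair. We call the fraction in (\ref{coarea}) the {\it weight}.

A transversal crossing of $\phi_{u,a}$ and $\phi_{u',a'}$ has a {\it type} $(D,\eta)$, a pair of powers of $2$. The first is defined by $D/2<|u-u'|\le D$. By (\ref{graph}) we then have $|a-a'|\lesssim D$. If $d=2$, we define $\eta\le1$ by $\eta D<|\phi'(t)-\psi'(t)|\le2\eta D$. If $d\ge3$, we put $\eta=1$. For any given pair of graphs,
\begin{equation}\label{weight}
\text{the crossings of type $(D,\eta)$ have total weight at most } C/(\eta D).
\end{equation}
For $d=2$ this holds because two circles meet at most twice. For $d\ge3$ it suffices to show that $|\{|t|\le2:|\phi-\psi|\le s\}|\lesssim s/D$. If $|\kappa-\kappa'|\le|u-u'|/10$, a fixed directional derivative of $\phi-\psi$ is at least $cD$. Otherwise $\pm(\phi-\psi)$ has Hessian at least $cD$. In polar coordinates about its minimum point on the ball, its radial derivative is at least $cDr$, while $r^{d-2}dr\lesssim r\,dr$. In both cases the bound follows.

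In the plane we must show that crossings with small $\eta$ are rare. We lift curves to the space of triples $(t,\phi(t),\phi'(t))$, which is the Heisenberg group. The boxes below are lifts of the tangency rectangles of Wolff \cite{W}; see \cite{Ga} for a related bilinear inequality. The next lemma was suggested by the qualitative results of \cite{DP}. Its proof combines the iteration of flows from \cite{Ch}, a splitting in the spirit of \cite{ACP}, and the induction on scales from \cite{Gu}.

A {\it box of size $r$} is a set
$$\{(t,z,p):\ |t-t_0|\le r,\ |p-p_0|\le r,\ |z-z_0-p_0(t-t_0)|\le r^2\}$$
with centre $(t_0,z_0,p_0)\in r\Z\times r^2\Z\times r\Z$. Every point satisfies these inequalities for some box even after their right sides are halved. A function $\phi$ {\it meets} a box if some $(t,\phi(t),\phi'(t))$ lies in it.

\medskip
{\bf Lemma 2} {\it There is an integer $J\ge2$ with the following property. For $i=0,1$ let $\mu_i$ be a finite measure on the functions $\phi\in C^2(\R)$ with $|\phi''-i|\le J^{-2}$ (class $i$), and let $n_i(Q)$ be the measure of those which meet $Q$. If $W\subset\R^3$ is bounded and $r=J^{-2n}$, $n\ge0$, then
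$$\sum_Q\big(n_0(Q)n_1(Q)\big)^{8/15}\le C_W\,r^{-17/20}\big(\|\mu_0\|\|\mu_1\|\big)^{8/15},$$
where the sum is over the boxes of size $r$ which intersect $W$.}

\medskip
Proof of {\bf Lemma 2}:

Constants in this proof do not depend on $J$. Every box of size $r/J$ lies in a box of size $r$; we choose one and call it the parent. By iteration, it is enough to show that the grandchildren $Q$ of any box $P$ satisfy
\begin{equation}\label{onestep}
\sum_Q(n_0(Q)n_1(Q))^{8/15}\le J^{17/10}(n_0(P)n_1(P))^{8/15}.
\end{equation}
The substitution $\phi\mapsto r^{-2}(\phi(t_0+rt)-z_0-p_0rt)$ preserves the classes and carries the descendants of $P$ to boxes. So we may assume that $P$ has size $1$ and centre $0$, and that the $\mu_i$ are probability measures on functions meeting $P$. Note that a function of either class meets $O(1)$ boxes of a given size $r\le1$ with a given $t_0$.

{\it Step 1.} Let $N$ be $J$ or $J^2$, and let $\cQ$ be a nonempty family of boxes of size $1/N$ in $P$, with set of centres $Z$. Suppose that for each $Q\in\cQ$ and each $i$, some function of class $i$ meets $Q$ and at least $qN$ members of $\cQ$. We claim that the $C/N$-neighbourhood of $Z$ has volume at least $cq^4$.

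Put $\Phi_i^s(t,z,p)=(t+s,\,z+ps+is^2/2,\,p+is)$. The lift of a function of class $i$ follows this flow up to an error $O(1/N)$. So if $\zeta$ is within $O(1/N)$ of $Z$, then so is $\Phi_i^s\zeta$, for a set of $s\in[-3,3]$ of measure at least $cq$. Start from a point $\zeta\in Z$ and apply this three times. The point $\Phi_0^{s_3}\Phi_1^{s_2}\Phi_0^{s_1}\zeta$ is then within $C/N$ of $Z$ for a set of $(s_1,s_2,s_3)$ of measure at least $cq^3$ on which $|s_2|\ge cq$. For $s_2\neq0$ this map of $(s_1,s_2,s_3)$ is injective and has Jacobian $|s_2|$. The claim follows.

{\it Step 2.} Let $\cQ$ be a family of grandchildren of $P$. Say that $Q\in\cQ$ is {\it $i$-rich} if both of the following hold:

(a) some function of class $i$ meets $Q$ and at least $qJ^2$ members of $\cQ$;

(b) some function of class $i$ meets $Q$ and at least $qJ$ members of $\cQ$ with the same parent as $Q$.

\noindent Suppose that $\cQ$ is nonempty and all its members are $0$-rich and $1$-rich. The $CJ^{-2}$-neighbourhood of a child of $P$ has volume $O(J^{-4})$. So by (a) and Step 1, the members of $\cQ$ have at least $cq^4J^4$ parents. By (b) and Step 1, applied after rescaling, each of these parents has at least $cq^4J^3$ children in $\cQ$. Hence $\#\cQ\ge cq^8J^7$.

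{\it Step 3.} Now let $\cQ$ be any nonempty family of grandchildren, and take $q=C(J^{-7}\#\cQ)^{1/8}$ with $C$ large. By Step 2 we can remove all its members one at a time, so that each fails to be $i$-rich in the remaining family for some $i$. This splits $\cQ$ into $\cQ_0$ and $\cQ_1$.

A function of class $i$ meets fewer than $qJ^2$ of the boxes in $\cQ_i$ which failed (a), as we see by considering the first of them to be removed. In each of the $O(J)$ parents which it meets, it likewise meets fewer than $qJ$ of those which failed (b). Therefore $\sum_{\cQ_i}n_i\lesssim qJ^2$. Trivially $\sum_{\cQ}n_{1-i}\lesssim J^2$. By Cauchy--Schwarz,
$$\sum_{\cQ}\sqrt{n_0n_1}\lesssim q^{1/2}J^2\lesssim J^{25/16}(\#\cQ)^{1/16}.$$
So at most $Cs^{-16/15}J^{5/3}$ grandchildren have $\sqrt{n_0n_1}\ge s$. There are $O(J^8)$ grandchildren in all. Summing over dyadic $s\in[J^{-8},1]$, we bound the left side of (\ref{onestep}) by $CJ^{5/3}\log J$. This is at most $J^{17/10}$ for large $J$.\done

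{\bf Lemma 3} {\it Let $\mu$ be admissible, with mass at most $\Theta D$ on every ball of radius $D$, and let $\Gamma\ge\Theta$. Then the crossings of type $(D,\eta)$ at points where $m\le\Gamma$ have $\pi$-measure at most
$$C\eta^{1/60}\,\Gamma^{14/15}\,\Theta^{1/15}\|\mu\|,$$
where $C$ depends only on $d$.}

\medskip
Proof of {\bf Lemma 3}:

By (\ref{weight}) this measure is at most $C\Theta\|\mu\|/\eta$. So we may assume that $d=2$ and $\eta\le1/100$. By (\ref{graph}), a crossing of this type has $|\kappa-\kappa'|\ge D/4$.

Divide $\cS$ into cubes of side $\epsilon_0D$. Each cube has such crossings with $O(1)$ cubes. So it suffices to treat the restrictions $\mu_0,\mu_1$ of $\mu$ to two cubes, with $\|\mu_0\|+\|\mu_1\|$ in place of $\|\mu\|$. Take $\phi_0$ and $\phi_1$ from the two cubes with such a crossing, and put $A=\kappa_0-\kappa_1$. Replace each $\phi$ by $(\phi-\phi_0)/A$ and divide the measures by $|A|$. This preserves the values of $m$ and divides $\pi$ by $|A|$.

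The new functions are bounded in $C^2[-2,2]$ and have $\phi''=i+O(\epsilon_0)$. For small $\epsilon_0$ they extend to functions of class $i$. At the crossings in question their slopes differ by an amount in $[\eta,8\eta]$. Choose $r=J^{-2n}\in[16\eta,16J^2\eta]$. Then the two lifts of each such crossing lie in a common box $Q$ of size $r$.

Let $I(Q)$ be the measure of the crossings belonging to $Q$. By (\ref{weight}), $I(Q)\lesssim n_0n_1/r$. By the first equality in (\ref{coarea}) and $m\le\Gamma$, also $I(Q)\le2r\Gamma\min(n_0,n_1)$. Hence
$$I(Q)\lesssim(n_0n_1/r)^{1/15}(r\Gamma\sqrt{n_0n_1})^{14/15}=\Gamma^{14/15}r^{13/15}(n_0n_1)^{8/15}.$$
We sum by Lemma 2, noting that $\frac{13}{15}-\frac{17}{20}=\frac1{60}$, and undo the normalization. The result is $C\eta^{1/60}\Gamma^{14/15}D^{-1/15}(\|\mu_0\|\|\mu_1\|)^{8/15}$. It remains to use $\|\mu_i\|\le\Theta D$.\done

We also need an inequality of Kakeya type. For $d\ge3$ such bounds go back to Kolasa and Wolff \cite{KoW}. For circles, the theorem of \cite{W} loses a factor $\delta^{-\epsilon}$, which is too much for our purpose.

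\medskip
{\bf Lemma 4} {\it Let $\mu$ be a measure on the part of $\cS$ where $|u|\le\epsilon_0/2$ and $|a|\le1$, with mass at most $r$ on every ball of radius $r$, for all $r$. Let $0\le H\le1$ be continuous, let $0<\delta\le\frac12$, and put $H^*(t,z)=\sup_{|h|\le\delta}H(t,z+h)$. Then
$$\iint_{|t|\le1}H(t,\phi(t))\,dt\,d\mu(\phi)\le C\log(1/\delta)\,\|H^*\|_1^{1/16},$$
where $C$ depends only on $d$.}

\medskip
Proof of {\bf Lemma 4}:

We may assume $0<\|H^*\|_1\le1$. Convolve $\mu$ with the uniform probability measure on $[0,c\delta]^{d+1}$. The new measure is admissible, and for small $c$ the left side is at most $\int H^*m$, where $m$ is formed from the new measure. Lemma 3 applies to it with $\Theta=\min(1,CD/\delta)$. Summing over all types we get, for $\Gamma\ge1$,
$$\int_{m\le\Gamma}m^2\lesssim\Gamma^{14/15}\log(1/\delta).$$
A dyadic decomposition of $\{m>\Gamma\}$ now gives $\int H^*m\le\Gamma\|H^*\|_1+C\Gamma^{-1/15}\log(1/\delta)$. Take $\Gamma=\|H^*\|_1^{-15/16}$.\done

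\noindent{\bf 3. The $L^2$ estimate.}

\medskip
Proof of {\bf Theorem 2}:

After a dilation we have $R=1$. Splitting $T$ into boundedly many cones and rotating, we may assume $|u(y)|\le\epsilon_0$ on $T$. Fix $L\ge20$, let $M\ge10L$, and put $\tau=|T|>0$. No constant below depends on $T$ or $M$.

Let $\phi_{y,x}=(u(y),\ell_{u(y)}(x))$ be the sphere with centre $y$ through $x$. Let $X^y$ be the part of $X$ in the shell $|\ell_{u(y)}|\le1$. Define $\mu$ by
$$\int F\,d\mu=\Ex\sum_{y\in X\cap T}|y|^{1-d}\sum_{x\in X^y}F(\phi_{y,x}).$$
By (\ref{pair}), $\mu$ is admissible and $\|\mu\|\lesssim\tau$. Hence also $\int m\lesssim\tau$.

Let $W_y$ be the union of the graphs $\phi_{u(y),a}$, $|a|\le1$, over $|t|\le1$, so that $B_1\subset W_y\subset B_3$. A random rotation about $y$ distributes $x\in X^y$ uniformly on its sphere. In $W_y$ this distribution is comparable to $|y|^{1-d}dt$. So by (\ref{rot}), for $F\geq0$ the integral $\int Fm$ is comparable to $\Ex\sum_{y\in X\cap T}\sum_{x\in X\cap W_y}F(x)$. By (\ref{pair}), almost everywhere
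\begin{equation}\label{m}
m\lesssim K*\chi_T\le k,\qquad\text{and}\qquad m\gtrsim K*\chi_T\ \text{ on }B_1.
\end{equation}
We set $\mu_x=0$ on the exceptional null set, so that $m\le C$ everywhere. The graphs in a ball of radius $D$ cover a set of volume $O(D)$, so the ball has mass $O(D)$.

Let $p_\phi(D,\eta)$ be the $\pi_\phi$-measure of the crossings of type $(D,\eta)$. Then
\begin{equation}\label{sump}
\sum_{D,\eta}p_\phi(D,\eta)\le C .
\end{equation}
Call a crossing $(\phi,\psi,t)$ of type $(D,\eta)$ {\it ordered} if $p_\phi(D,\eta)\le p_\psi(D,\eta)$. Let $U(\phi)\le C$ be the $\pi_\phi$-measure of the ordered crossings. By symmetry, $\int m^2\le2\int U\,d\mu$.

We will count pairs of concentric spheres, each carrying a crossing. Put
$$\Xi=\Ex\sum_{y\in X\cap T}|y|^{1-d}\sum_{\substack{x_1,x_2\in X^y\\20\le|x_1-x_2|\le L}}U(\phi_{y,x_1})\,U(\phi_{y,x_2}).$$
Cover the shell about $y$ by $O((|y|/L)^{d-1})$ disjoint cubes of diameter $L$. Apply Cauchy--Schwarz with respect to the expectation, the point $y$ and the cube. The pairs with $|x_1-x_2|<20$ contribute $O(\tau)$, so
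\begin{equation}\label{CS}
\Big(\int m^2\Big)^2\le4\Big(\int U\,d\mu\Big)^2\le CL^{1-d}\,\tau\,(\tau+\Xi).
\end{equation}
We will prove that
\begin{equation}\label{Xi}
\Xi\le C_L\,\tau^{1+1/500}.
\end{equation}
The theorem then follows from (\ref{m}) and (\ref{CS}) by choosing first $L$ and then $M$.

Expand each factor $U$ as an integral over crossings. At the cost of a factor $2$, we keep only the part where the first crossing has $D$ at least as large as the second. By (\ref{coarea}) and (\ref{rot}), as above, we may place the second crossing at the point $x_2$ itself. Write $\sum^*$ for the sum over $y\in X\cap T$, $x_1\in X^y$ and $x_2\in X\cap W_y$ with $20\le|x_1-x_2|\le L$. Put $\phi=\phi_{y,x_1}$, $\psi_i=(u_i,a_i)$ and $\Delta=|u(y)-u_2|$. Then $\Delta>0$ almost everywhere, and
\begin{equation}\label{conf}
\Xi\lesssim\Ex\sum\nolimits^*\int\pi_\phi\{(\psi_1,t)\text{ ordered, with }D\ge\Delta\}\,d\mu_{x_2}(\psi_2).
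\end{equation}

We have two ways of estimating parts of (\ref{conf}). First, use (\ref{rot}) in reverse and note that there are at most $C_L$ points $x_2$ for each $x_1$. This gives, for $F\ge0$,
\begin{equation}\label{marg}
\Ex\sum\nolimits^*F(\phi)\le C_L\int F\,d\mu .
\end{equation}
In particular we may use the second equality of (\ref{coarea}) in (\ref{conf}).

Second, put $a^*=\ell_{u_2}(x_1)$, so that $(u_2,a^*)$ is the sphere through $x_1$ concentric with $\psi_2$. By (\ref{lip}) it is within $C_L\Delta$ of $\phi$, but it does not depend on $y$. Suppose that, in some part of (\ref{conf}), the total weight of the crossings of $\phi$ with $\psi_1$ is bounded by a function $w(\psi_1,u_2,a^*)$. The sum over $y$ then costs only the factor $X(T)\le k$. We apply (\ref{pair}) to $x_2$ and $x_1=x_2+v$, and use $\|\mu\|\int m\lesssim\tau^2$. This part is therefore at most
\begin{equation}\label{count}
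C\tau^2\sup_{\psi_1,u_2,x_2}\int_{20\le|v|\le L}w\big(\psi_1,u_2,\ell_{u_2}(x_2+v)\big)\,dK(v).
\end{equation}
For a single type with $D\ge\Delta$, (\ref{weight}) lets us take $w=C(\eta D)^{-1}\chi\{|a^*-a_1|\le C_LD\}$. By (\ref{spread2}) its integral is at most $C_L/\eta$. Putting $\eta_*=\tau^{1/4}$, we obtain:

$(*)$ {\it If the type is confined to a set of at most $n$ types with $\eta\ge\eta_*$, and this set is determined by $\psi_1$ and $u_2$, then the contribution to (\ref{conf}) is at most $C_Ln\tau^2/\eta_*$.}

Let $s(\eta)=\min(\eta,\eta_*)^{1/120}$ and let $c_L\le1/4$ be small. Four cases cover (\ref{conf}).

{\it Case 1: $p_\phi(D,\eta)>s(\eta)$ and $\eta\ge\eta_*$.} The crossing is ordered, so $p_{\psi_1}(D,\eta)>\eta_*^{1/120}$. By (\ref{sump}), each $\psi_1$ has at most $C\eta_*^{-1/120}$ such types. By $(*)$ the contribution is at most $C_L\tau^{3/2}$.

{\it Case 2: $p_\phi(D,\eta)>s(\eta)$ and $\eta<\eta_*$.} Now both $\phi$ and $\psi_1$ belong to $\cS_{D,\eta}=\{\psi:p_\psi(D,\eta)>\eta^{1/120}\}$. By (\ref{sump}), $\sum_D\mu(\cS_{D,\eta})\lesssim\eta^{-1/120}\tau$. We use (\ref{marg}), and apply Lemma 3 to the restriction of $\mu$ to $\cS_{D,\eta}$ with $\Gamma=\Theta=C$. The contribution is at most
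$$C_L\sum_{\eta<\eta_*}\sum_D\eta^{1/60}\mu(\cS_{D,\eta})\le C_L\,\eta_*^{1/120}\tau .$$

{\it Case 3: $p_\phi(D,\eta)\le s(\eta)$ and $\Delta\ge c_L\eta^2D$.} Given $\Delta$ and $\eta$, there are at most $C_L\log(2/\eta)$ possible values of $D\ge\Delta$. By (\ref{marg}) the contribution is at most
$$C_L\tau\sum_\eta s(\eta)\log(2/\eta)\le C_L\,\eta_*^{1/120}\log^2(2/\eta_*)\,\tau .$$

{\it Case 4: $\Delta<c_L\eta^2D$.} If $d\ge3$, then $\eta=1$ and $D/4<|u_1-u_2|<2D$, so $(*)$ applies with $n=3$.

Let $d=2$. For small $c_L$ we have $|a^*|\le2$. The function $\psi_1-\phi$ vanishes at $t$, its derivative there has size between $\eta D$ and $2\eta D$, and its second derivative is $O(D)$. So on $[t-c\eta,t+c\eta]$ its derivative stays comparable to $\eta D$, and at the endpoints it takes values of opposite signs and of size at least $c\eta^2D/2$. The function $G=\psi_1-\phi_{u_2,a^*}$ differs from it by at most $C_Lc_L\eta^2D$ in $C^1$. Hence, for small $c_L$, it has a zero in $[-2,2]$ at which $0<|G'|\le4\eta D$. By (\ref{weight}) we may therefore take
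$$w(\psi_1,u_2,a^*)=C\chi_{[-2,2]}(a^*)\sum_{t}|G'(t)|^{-1},$$
where the sum is over the simple zeros of $G$ in $[-2,2]$.

Put $h(t)=\ell_{u_2}(t,\psi_1(t))$. The zeros of $G$ are the solutions of $h(t)=a^*$, and at them $|G'|$ is comparable to $|h'|$. The change of variables $a^*=h(t)$ gives $\int w\,da^*\le C$. By (\ref{count}) and (\ref{spread}) the contribution is at most $C_L\tau^2$.

Since $\eta_*^{1/120}=\tau^{1/480}$, the four cases give (\ref{Xi}).\done

\noindent{\bf 4. Case of constant periodizations.}

\medskip
Proof of {\bf Theorem 1}$'$:

Suppose that $X(E)=k$ almost surely. By Section 1, $X\in\cY$, $\lambda|E|=k$, and
\begin{equation}\label{main}
\alpha f+K*f=k\quad\text{almost everywhere.}
\end{equation}
In particular $K*f\le k-1$ almost everywhere on $E$. Fix a radial $\varphi\ge0$ in $C_c^\infty(B_1)$ with integral $1$, and put $\varphi_\delta(x)=\delta^{-d}\varphi(x/\delta)$.

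By the Bochner--Schwartz theorem, $\hat\gamma$ is a positive radial measure. Testing against Gaussians gives $\hat\gamma(B_r)\lesssim r^d$ for $r\ge1$. Convolving (\ref{main}) with a Gaussian and taking Fourier transforms, we find $\hat f\hat\gamma=k\delta_0$. So $\hat\gamma=\lambda\delta_0$ near the origin. The Fourier transform of the measure on the unit sphere is $O(|y|^{-1/2})$, and therefore
\begin{equation}\label{equi}
|\gamma*\varphi_\delta(y)-\lambda|\lesssim\int_{|\xi|\ge c}\frac{|\hat\varphi(\delta\xi)|}{(|\xi||y|)^{1/2}}\,d\hat\gamma(\xi)\lesssim\delta^{-d}|y|^{-1/2}\qquad(0<\delta\le1).
\end{equation}
By uniform approximation, $K*F(y)\to\lambda\int F$ as $|y|\to\infty$ for every $F\in C_c$.

Put
$$\tau(M)=|E\setminus B_M|,\qquad f_R=f\chi_{B_R},\qquad \omega_R(\delta)=\sup_{|h|\le\delta}\|f_R(\cdot+h)-f_R\|_1,$$
and fix $R_0$ with $\lambda\tau(R_0)\le1/4$.

\medskip
{\bf Lemma 5} {\it We have $\tau(M)>0$ for all $M$. For all $R$ and $n$ we have $\omega_R(\delta)=O\big((\log\frac1\delta)^{-n}\big)$ as $\delta\to0$.}

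\medskip
Proof of {\bf Lemma 5}:

Choose $r_0$ with $K(B_{r_0})\le1/4$, and let $M\ge R+1$. Let $K_1$ be the restriction of $K$ to $r_0\le|v|\le2M$. Put $F_1=K_1*f$ and $F_2=K*\chi_{E\setminus B_M}$. If $x\in B_R$, $|h|\le1$ and $f(x+h)\ne f(x)$, then (\ref{main}) gives, for almost all such $x$,
$$1\le\alpha\le\tfrac14+|F_1(x+h)-F_1(x)|+F_2(x+h)+F_2(x).$$
Therefore
\begin{equation}\label{holes}
\int_{B_R}|f(x+h)-f(x)|\,dx\lesssim\|F_1(\cdot+h)-F_1\|_2^2+\int_{B_{R+1}}F_2^2 .
\end{equation}
Since $|\hat K_1(\xi)|\lesssim M^d|\xi|^{-1/2}$, we have $\int|\xi||\hat F_1|^2\lesssim M^{2d}$. So the first term on the right is $O(M^{2d}|h|)$. For fixed $M$ it is $o(|h|)$, by dominated convergence.

If $\tau(M)=0$ for some $M$, the left side of (\ref{holes}) is thus $o(|h|)$ for every $R$. Then $f$ has zero distributional gradient, which is impossible. This proves the first assertion.

Now take $\delta=M^{-2d-1}$. By (\ref{holes}) and {\bf Theorem 2}, for each fixed $R$,
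\begin{equation}\label{om}
\omega_R(\delta)\le o(\tau(M))+O(1/M)\qquad\text{as }M\to\infty .
\end{equation}
For an inequality in the other direction, let $|y|\ge\delta^{-3d}$ with $M$ large. By (\ref{equi}), $K*f_{R_0}*\varphi_\delta(y)\ge k-\frac12$. For almost all $y\in E$ we have $K*f_{R_0}(y)\le k-1$, and hence $K*|f_{R_0}*\varphi_\delta-f_{R_0}|(y)\ge\frac12$. Integrating over these $y\in E$ and using $K*f\le k$, we get
$$\tau(\delta^{-3d})\le2k\,\omega_{R_0}(\delta).$$

Let $A=3d(2d+1)$ and $\tilde\tau(M)=\tau(M)+M^{-1/2}$. The last two displays show that $\tilde\tau(M^A)/\tilde\tau(M)\to0$. Iterating along $M=2^{A^j}$ and using monotonicity, we obtain $\tau(M)=O((\log M)^{-n})$ for every $n$. The second assertion now follows from (\ref{om}).\done

The next lemma finds points from which a distant point of $E$, in an almost fixed direction, is seen with a definite probability.

\medskip
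{\bf Lemma 6} {\it There are a unit vector $e$ and a number $c_1>0$ with the following property. For $\beta>0$ let $V_\beta=\{v:|v|>1/\beta,\ |v/|v|-e|<\beta\}$. Then for every $\beta$ there is a set of $x\in B_{R_0+1}$ of positive measure for which $X_x$ has a point in $E\cap(x+V_\beta)$ with probability at least $c_1$.}

\medskip
Proof of {\bf Lemma 6}:

By Lemma 5 and compactness of the sphere, there is an $e$ such that $|E\cap V_\beta|>0$ for all $\beta$. Fix $\zeta\in C_c(B_{R_0+1})$ with $\chi_{B_{R_0}}\le\zeta\le1$, and put $d\xi=\lambda\zeta\,dx$. Fix $\beta$. Let $K_\beta$ be the restriction of $K$ to $V_\beta\cup(-V_\beta)$, and let $S$ be the essential supremum of $K_\beta*f$ on $B_{R_0+1}$. We will show that $S\|\xi\|\ge3/4$.

Choose $y_j\in E\cap V_{1/j}$ and define measures $\xi_j$ by $\int F\,d\xi_j=K*(\zeta F)(y_j)$. They converge weakly to $\xi$. If $N$ is a null set, then $K*\chi_N=0$ almost everywhere. So we can choose $y_j$ such that $K*f(y_j)\le k-1$, and such that (\ref{main}) and $K_\beta*f\le S$ hold $\xi_j$-almost everywhere. Then $\int f\,d\xi_j\le k-1$, whereas $\int f\,d\xi\ge k-\frac14$. By (\ref{main}),
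\begin{equation}\label{excess}
\liminf_j\int K*f\,d\xi_j\ge\int K*f\,d\xi+\tfrac34 .
\end{equation}

For $\beta'<\beta$, let $K'$ be the restriction of $K$ to the set where $|v|\ge\beta'$ and $|v/|v|\pm e|\ge\beta'$ for both signs. Let $K''$ be the restriction of $K-K'$ to $|v|\le1/\beta$. Then $K\le K'+K''+K_\beta$. Also $\|K''\|\to0$ as $\beta'\to0$, because $K$ gives no mass to the line $\R e$.

Each $\xi_j$ is dominated by a mixture, of bounded total weight, of surface measures on pieces of spheres in $B_{R_0+1}$. Their normal lines tend to $\R e$. So Lemma 1 gives $\int K'*|F|\,d\xi_j\le C_{\beta'}\|F\|_1$ for large $j$, and the same bound is clear for $\xi$. Approximating $f$ in $L^1$ by functions in $C_c$, we conclude that
$$\int K'*f\,d\xi_j\to\int K'*f\,d\xi\le\int K*f\,d\xi .$$
By (\ref{excess}), $(S+\|K''\|)\|\xi\|\ge3/4$. Letting $\beta'\to0$ proves our claim.

The cones shrink as $\beta$ decreases. So, replacing $e$ by $-e$ if necessary, we find for every $\beta$ that $\int_{V_\beta}f(x+v)\,dK(v)\ge1/(4\|\xi\|)$ on a subset of $B_{R_0+1}$ of positive measure. This integral is the expected number of points of $X_x$ in $E\cap(x+V_\beta)$. By (\ref{camp}), for almost every $x$ that number is almost surely at most $k$. We may take $c_1=1/(4k\|\xi\|)$.\done

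We can now finish the proof of {\bf Theorem 1}$'$. A rotation about a distant point of $E$ keeps that point in $E$, so it leaves at most $k-1$ points in the central part. We will show that a suitable random rotation leaves almost $k$ points there on average.

Choose $R\ge R_0+1$ with $\lambda\tau(R)\le c_1/4$. After a dilation and a rotation, which preserve the conclusions of Lemmas 5 and 6, we may assume that $R=1/4$ and $e=(0,\dots,0,-1)$. For $j\ge2$ put $F_j=f_R*\varphi_{2^{-j}}$ and $H_j=|F_{j+1}-F_j|$. These functions vanish outside $B_{1/2}$.

Let $L\ge24$, take $z_0\perp e$ with $|z_0|=L-2$, and let $Z$ be the unit ball about $z_0$ in the hyperplane $e^\perp$. Let $x\in B_R$ and $\delta\le1/2$. Apply Lemma 1 to $\Sigma=x+Z$ and $|F_j-F_j*\varphi_\delta|$ with $\beta=1$, and apply (\ref{equi}) to $F_j*\varphi_\delta$. This shows that the mean of $K*F_j$ over $x+Z$ is at least
$$\lambda|E\cap B_R|-C\omega_R(\delta)-C\delta^{-d}L^{-1/2}.$$
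Choosing first $\delta$ and then $L$, we get
\begin{equation}\label{mean}
\frac1{|Z|}\int_ZK*F_j(x+z)\,dz\ge k-\frac{c_1}2\qquad\text{for all $x\in B_R$ and $j\ge2$.}
\end{equation}
From now on $L$ is fixed.

Almost surely, $X\in\cY$, $X(E)=k$, and all points of $X$ are Lebesgue points of $f_R$. By (\ref{rot}) and (\ref{camp}), for almost every $x$ these three properties almost surely hold for $\theta X_x$, for every $y\in X_x$ and almost every rotation $\theta$ about $y$. Let $\beta$ be small, and take such an $x\in B_R$ from the set in Lemma 6. Let $\Omega$ be the event in that lemma. On $\Omega$, choose measurably a point $y\in X_x\cap E\cap(x+V_\beta)$.

Given $X_x$, let $\theta$ have the law $d_y\theta$ conditioned on $|\theta x-x-z_0|\le1$. The point $y=\theta y$ lies in $E\setminus B_R$, so $(\theta X_x)(f_R)\le k-1$. Also $F_i\to f_R$ at every point of $\theta X_x$. Thus almost surely on $\Omega$, for every $j\ge2$,
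\begin{equation}\label{last}
1\le\big(k-(\theta X_x)(F_j)\big)+\sum_{i\ge j}(\theta X_x)(H_i).
\end{equation}

Consider the first term. The motion $\theta$ is a uniform rotation about the axis through $x$ and $y$ (trivial if $d=2$), followed by the smallest rotation about $y$ which takes $x$ to $\theta x$. The point $\theta x$ is uniform on a spherical cap close to $x+Z$. So as $\beta\to0$, the law of $\theta$ approaches weakly, uniformly in $x$ and $y$, that of
$$\theta^*:\ x'\mapsto x+z+\rho(x'-x).$$
Here $z$ is uniform in $Z$, $\rho$ is uniform in the stabilizer of $e$, and $z,\rho,X_x$ are independent. For fixed $j$ the functions $\theta\mapsto(\theta Y)(F_j)$, $Y\in\cY$, are bounded and equicontinuous. So we may replace $\theta$ by $\theta^*$ in the expectation of the first term, with an error which tends to $0$ with $\beta$.

By (\ref{smooth}), $k-(\theta^*X_x)(F_j)\ge0$. Given $z$, the set $\theta^*X_x$ has the law of $X_{x+z}$. Dropping the restriction to $\Omega$ and using (\ref{mean}), we obtain for fixed $j$
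\begin{equation}\label{first}
\Ex\,\chi_\Omega\big(k-(\theta X_x)(F_j)\big)\le\frac{c_1}2+o(1)\qquad\text{as }\beta\to0 .
\end{equation}

Now consider the sum in (\ref{last}). If $H_i(\theta x')\ne0$, then $20\le|x'-x|\le L$ and $|\ell_{u(y)}(x')|\le1$. Define a measure $\mu$ by
$$\int F\,d\mu=\Ex\,\chi_\Omega\sum_{x'}F(\phi_{y,x'}),$$
where the sum is over the $x'\in X_x$ with these two properties. For small $\beta$ we have $|u(y)|\le\epsilon_0/2$ and $|y|\ge10L$. If $\phi_{y,x'}$ is within $r$ of a point $(u,a)$ in the support of $\mu$, then $|\ell_u(x')-a|\le C_Lr$ by (\ref{lip}). This condition does not involve $y$. So by (\ref{spread2}), every ball of radius $r$ has $\mu$-measure at most $C_Lr$.

The law of $\theta$ was obtained by conditioning on a set of measure at least $c|y|^{1-d}$. Hence the law of $\theta x'$ is at most $C$ times the surface measure on the sphere $\phi_{y,x'}$. With $\delta=2^{-i}$ in Lemma 4,
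$$H_i^*(x')\lesssim2^{id}\int_{|h|\le2^{1-i}}|f_R(x'+h)-f_R(x')|\,dh,$$
so $\|H_i^*\|_1\lesssim\omega_R(2^{1-i})\lesssim i^{-48}$ by Lemma 5. Lemma 4 gives
\begin{equation}\label{second}
\Ex\,\chi_\Omega(\theta X_x)(H_i)\lesssim\iint_{|t|\le1}H_i(t,\phi(t))\,dt\,d\mu(\phi)\le C_L\,i^{-2},
\end{equation}
uniformly for small $\beta$.

Take expectations over $\Omega$ in (\ref{last}). By (\ref{first}) and (\ref{second}),
$$c_1\le\frac{c_1}2+\frac{C_L}j+o(1).$$
Choosing $j$ large and then $\beta$ small, we reach a contradiction. This proves {\bf Theorem 1}$'$, and with it {\bf Theorem 1}.\done

\noindent{\bf Final remarks}: 1. Theorem 1 fails for $d=1$, with $E=[0,1)$ and $\Lambda=\Z$. It also fails for general nonnegative functions. If $\Lambda$ is a lattice and $\hat f$ is supported in a small enough ball about the origin, then all the periodizations of $f$ equal the same constant.

2. We do not treat sets $E$ of infinite measure, for which $\Lambda$ must have density zero by (\ref{dens}). There is then the trivial solution in which $E=\R^d$ and $\Lambda$ is one point. The paper \cite{KP2} excludes larger finite sets and $\Z\times\{0\}$. Our use of an invariant process and of (\ref{equi}) requires positive density.

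\begin{thebibliography}{KoW}

\bibitem[ACP]{ACP} G. Alberti, M. Cs\"ornyei and D. Preiss, Structure of null sets in the plane and applications, European Congress of Mathematics, Eur. Math. Soc., 2005, 3--22.

\bibitem[B]{B} J. Beck, On a lattice point problem of H. Steinhaus, Studia Sci. Math. Hungar. 24 (1989), 263--268.

\bibitem[CM]{CM} W. K. Chan and R. D. Mauldin, Steinhaus tiling problem and integral quadratic forms, Proc. Amer. Math. Soc. 135 (2007), 337--342.

\bibitem[Ch]{Ch} M. Christ, Convolution, curvature, and combinatorics: a case study, Internat. Math. Res. Notices 1998, 1033--1048.

\bibitem[Co]{Co} A. C\'ordoba, The Kakeya maximal function and the spherical summation multipliers, Amer. J. Math. 99 (1977), 1--22.

\bibitem[Cr]{Cr} H. T. Croft, Three lattice-point problems of Steinhaus, Quart. J. Math. 33 (1982), 71--83.

\bibitem[DV]{DV} D. J. Daley and D. Vere-Jones, An Introduction to the Theory of Point Processes, vol. II, 2nd ed., Springer, 2008.

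\bibitem[DP]{DP} G. De Philippis, A. Marchese, A. Merlo, A. Pinamonti and F. Rindler, On the converse of Pansu's theorem, arXiv:2211.06081.

\bibitem[Ga]{Ga} Y. Galanos, A bilinear Kakeya inequality in the Heisenberg group, arXiv:2604.02984.

\bibitem[Gu]{Gu} L. Guth, A short proof of the multilinear Kakeya inequality, Math. Proc. Cambridge Philos. Soc. 158 (2015), 147--153.

\bibitem[JM]{JM} S. Jackson and R. D. Mauldin, On a lattice problem of H. Steinhaus, J. Amer. Math. Soc. 15 (2002), 817--856.

\bibitem[KoW]{KoW} L. Kolasa and T. Wolff, On some variants of the Kakeya problem, Pacific J. Math. 190 (1999), 111--154.

\bibitem[K]{K} M. N. Kolountzakis, A new estimate for a problem of Steinhaus, Internat. Math. Res. Notices 1996, 547--555.

\bibitem[KP1]{KP1} M. N. Kolountzakis and M. Papadimitrakis, The Steinhaus tiling problem and the range of certain quadratic forms, Illinois J. Math. 46 (2002), 947--951.

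\bibitem[KP2]{KP2} M. N. Kolountzakis and M. Papadimitrakis, Measurable Steinhaus sets do not exist for finite sets or the integers in the plane, Bull. London Math. Soc. 49 (2017), 798--805.

\bibitem[KW]{KW} M. N. Kolountzakis and T. Wolff, On the Steinhaus tiling problem, Mathematika 46 (1999), 253--280.

\bibitem[Ko]{Ko} O. Kovrijkine, On the $L^2$-norm of periodizations of functions, arXiv:math/0202020.

\bibitem[L]{L} K. Lai, Common tiling functions with small support, arXiv:2608.24879.

\bibitem[W]{W} T. Wolff, A Kakeya-type problem for circles, Amer. J. Math. 119 (1997), 985--1026.

\end{thebibliography}
\end{document}
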